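\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{Step #1.}\ }
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Convergence to equilibrium for self-stabilizing processes\\ in a general confining landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
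We prove that the law of a McKean--Vlasov diffusion of gradient type in $\R^d$ converges to a single stationary measure, at every temperature and with no hypothesis on the set of stationary measures. The potentials are of class $C^1$ and satisfy growth conditions at infinity; neither convexity nor analyticity is required. When the confinement is at most quadratic, the initial law must satisfy a moment condition. For bounded interactions, we show that this condition is optimal by constructing solutions without a limit. The method also removes the analyticity assumption from the convergence theorem of Choi, Jeong and Seo on the torus.
\end{abstract}

\section*{Introduction}

This paper concerns the limit, as $t\to\infty$, of the law of the nonlinear diffusion
\begin{equation}\tag{I}\label{sde}
X_t=X_0+\sqrt\varepsilon B_t-\int_0^t\nabla V(X_r)\,dr-\int_0^t\nabla (Wu_r)(X_r)\,dr,
\qquad u_r=\mathcal L(X_r).
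\end{equation}
Here $B$ is a Brownian motion in $\R^d$, $\varepsilon>0$, $V$ is the confining potential, $W$ is a symmetric interaction potential, and $Wu(x):=\int W(x,y)\,u(dy)$. Such equations go back to McKean \cite{McK}. The choice $W(x,y)=F(x-y)$ gives the self-stabilizing processes. The law solves the granular media equation
\begin{equation}\tag{II}\label{pde}
\partial_tu_t=\frac\varepsilon2\Delta u_t+\dv\big(u_t\,\nabla(V+Wu_t)\big),
\end{equation}
which decreases the free energy
\begin{equation}\tag{III}
\F(u):=\frac\varepsilon2\int u\log u+\int V\,du+\frac12\iint W\,du\,du .
\end{equation}
A \emph{stationary measure} is a probability measure $\mu$ proportional to $\exp[-\frac2\varepsilon(V+W\mu)]$.

For convex potentials the long-time behavior is well understood; see \cite{BCCP,CMV,CGM}. In a double-well landscape there may be several stationary measures \cite{Daw,HT}. Tugaut \cite{T1} proved weak convergence in dimension one, for an even polynomial double-well $V$ and an even convex polynomial $F$, under the hypothesis that there are exactly three stationary measures, with the symmetric one of highest free energy. He checked this hypothesis, or a substitute for it, when $\varepsilon$ is small and either $F'$ is linear or $V''(0)+F''(0)>0$.

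In general, the monotonicity of $\F$ only shows that $u_t$ approaches the \emph{set} of stationary measures \cite{T2,CGW}. Convergence has been deduced from further information on this set \cite{T2,Bas}. Such information is hard to obtain, and the set is not discrete when a continuous symmetry is broken. Near a stable stationary measure, convergence with a rate is proved in \cite{Cor,MR}.

The closest result with no hypothesis on the stationary measures is due to Choi, Jeong and Seo \cite{CJS}. On the flat torus, they prove that bounded solutions converge if $V$ is analytic and $F$ is analytic away from a singularity of at most Coulomb type. They ask whether non-analytic potentials can produce bounded solutions that do not converge, as happens for smooth gradient flows in finite dimension.

We prove convergence on the whole space for $C^1$ potentials, and we answer that question negatively. There are three ingredients.

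First, we write $\F$ as a relative entropy plus a remainder, as Monmarch\'e and Reygner \cite{MR} do for interactions given by moments. Since the energy is quadratic in the measure, the remainder is an analytic function on a Banach space of measures, however rough the potentials are. Simon's reduction \cite{Sim,Chi} then yields a \L ojasiewicz inequality. Analyticity in the density variable was used earlier on bounded domains, for nonlocal phase-field models \cite{FIP} and for chemotaxis \cite{FLP}.

Second, a logarithmic Sobolev inequality is not needed. It suffices to bound the relative entropy by a power greater than $1/2$ of the Fisher information, and moment bounds provide this, in the spirit of \cite{TV}.

Third, the initial law may have heavy tails and infinite free energy. We therefore condition the process on having already visited a fixed ball, and treat the remaining mass as a forcing term. Forced gradient flows are studied in \cite{HTa,CJ}. Here the conditioning changes with time, and we use an estimate on dyadic time windows which needs only the integrability of the forcing.

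Section~\ref{s:first} contains these tools. Section~\ref{s:global} proves the convergence, with a rate when all moments are finite. Section~\ref{s:opt} shows that the moment condition is optimal for bounded interactions, and Section~\ref{s:torus} treats the torus. Two technical proofs are left to the Appendix.

\subsection*{Assumptions}

We write $\jp x:=(1+|x|^2)^{1/2}$ and, for a signed measure $\eta$, $\|\eta\|_p:=\int\jp x^p\,d|\eta|$. The letters $c,C$ denote positive constants. The potentials satisfy:
\begin{itemize}
\item[(V-1)] $V\in C^1(\R^d)$ and $|\nabla V(x)|\le C\jp x^N$ for some $N$.
\item[(V-2)] $x\cdot\nabla V(x)\ge c\jp x^\alpha-C$ for some $\alpha>0$.
\item[(W-1)] $W\in C^1(\R^d\times\R^d)$ and $W(x,y)=W(y,x)$.
\item[(W-2)] $|\nabla_xW(x,y)|\le C\jp x^{a-1}\jp y^\beta$ for some $a\in(0,\alpha)$ and $\beta\ge0$.
\end{itemize}
An interaction $F$ which grows faster than $V$ fits this framework once $F(x)$ is moved into the confinement; see Corollary~\ref{c:self}.

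A \emph{solution} is any weak solution of \eqref{sde}, with filtration $(\mathscr A_t)$, such that $t\mapsto\|u_t\|_\beta$ is locally bounded. Uniqueness is never used. For existence in the self-stabilizing case, see \cite{HIP}. Put
\[
h(x):=\int_1^{\jp x}r^{\beta+1-\alpha}\,dr .
\]
We consider the following properties of a solution:
\begin{itemize}
\item[(B)] $\sup_{t\ge0}\|u_t\|_\beta<\infty$.
\item[(M)] $\int h\,du_0<\infty$.
\item[(FM)] $\|u_0\|_p<\infty$ for every $p$.
\end{itemize}
Property (B) is void if $\beta=0$, and it is necessary for the conclusion below. Property (M) is automatic if $\alpha>2$, or if $\alpha=2$ and $\beta>0$. It asks for a logarithmic moment if $\alpha=2$ and $\beta=0$, and for a moment of order $\beta+2-\alpha$ if $\alpha<2$. Our main result is the following.

\begin{mainthm}
Let $d\ge1$ and $\varepsilon>0$. For every solution satisfying \textup{(B)} and \textup{(M)}, there is a stationary measure $u_\infty$ such that $\|u_t-u_\infty\|_\beta\to0$.
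\end{mainthm}

For the potentials of \cite{T1}, both (B) and (M) hold for every solution.

\section{First results}\label{s:first}

\subsection{Preliminaries}

A linear change of time multiplies both potentials by $2/\varepsilon$ and reduces us to $\varepsilon=2$. We also replace $V$ by $V+W(\cdot,0)$ and $W$ by $W(x,y)-W(x,0)-W(0,y)+W(0,0)$. This preserves the drift and the assumptions, and changes $\F$ by a constant. Now $W(0,\cdot)=0$, and integration along rays gives
\begin{equation}\label{growth}
V(x)\ge c\jp x^\alpha-C,\qquad |W\eta(x)|\le C\|\eta\|_\beta\jp x^a,\qquad|\nabla W\eta(x)|\le C\|\eta\|_\beta\jp x^{a-1}.
\end{equation}

Let $s:=\max(a,\beta)$, and let $\M$ be the Banach space of signed measures with $\|\eta\|_s<\infty$. The symmetric form $Q(\eta,\eta'):=\iint W\,d\eta\,d\eta'$ is bounded on $\M$. We write $Q(\eta):=Q(\eta,\eta)$. For $v\in\M$, set
\[
Z(v):=\int e^{-V-Wv}\,dx,\qquad\Gamma(v):=\frac{e^{-V-Wv}}{Z(v)},\qquad\G(v):=-\log Z(v)-\frac12Q(v).
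\]
The stationary measures are the fixed points of $\Gamma$.

A \emph{moment class} is a set $\K$ of the form $\{v\text{ probability}:\|v\|_p\le M_p\text{ for all }p\in\mathbb N\}$, with finite $M_p$. It is closed in $\M$. On $\K$, the entropy $\Ent(v):=\int v\log v$ is bounded below and the other terms of $\F$ are bounded. In this section, constants may depend on $\K$.

Let $H$ denote the relative entropy. For $v\in\K$ and $\mu$ stationary, a direct computation gives
\begin{equation}\label{split}
\F(v)=H(v\,|\,\Gamma(v))+\G(v),\qquad \F(v)-\F(\mu)=H(v\,|\,\mu)+\tfrac12Q(v-\mu).
\end{equation}
For densities $v,w\in\K$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{hell}
\|v-w\|_p\le C_p\|\sqrt v-\sqrt w\|_{L^2}\le C_p\sqrt{H(v\,|\,w)}.
\end{equation}
Finally, if $\sqrt v\in H^1_{\rm loc}$, we put
\[
\xi(v):=\frac{\nabla v}v+\nabla V+\nabla Wv,\qquad I(v):=\int|\xi(v)|^2\,dv .
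\]
Otherwise, $I(v):=+\infty$.

\begin{lem}\label{l:gibbs}
The maps $\Gamma:\M\to\M$ and $\G:\M\to\R$ are real-analytic, and
\begin{equation}\label{dG}
d\G(v)\eta=Q(\Gamma(v)-v,\eta).
\end{equation}
Each operator $d\Gamma(v)$ is compact, and $\Gamma$ maps bounded sets to relatively compact sets.
\end{lem}

\begin{proof}
Since $a<\alpha$, the function $\jp x^pe^{R\jp x^a-V}$ is integrable for all $p$ and $R$. By \eqref{growth}, $\sum_n(-Wv)^ne^{-V}/n!$ is therefore a power series in $v$, with values in $\M$ and infinite radius of convergence. As $Z>0$, both maps are analytic. Differentiation gives \eqref{dG} and
\[
d\Gamma(v)\eta=-\Big(W\eta-\int W\eta\,d\Gamma(v)\Big)\Gamma(v).
\]
If $(\eta_n)$ is bounded in $\M$, then by \eqref{growth} a subsequence of $(W\eta_n)$ converges locally uniformly. Both compactness statements follow by dominated convergence.
\end{proof}

The next lemma replaces the logarithmic Sobolev inequality. Its first step is a variant of the Lyapunov method of \cite{BBCG}.

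\begin{lem}\label{l:lsi}
Let $\K$ be a moment class and $\gamma\in(0,1)$. For all $v\in\K$ with $I(v)\le1$,
\[
\|v-\Gamma(v)\|_s\le C\sqrt{I(v)},\qquad H(v\,|\,\Gamma(v))\le C\,I(v)^\gamma .
\]
If $N=\alpha-1\ge1$, one may take $\gamma=1$.
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma(v)=e^{-U}$ and $I=I(v)$. Uniformly in $v\in\K$,
\[
x\cdot\nabla U\ge c\jp x^\alpha-C,\qquad|\nabla U|\le C\jp x^N,\qquad c\jp x^\alpha-C\le U\le C\jp x^{N+1}.
\]
Let $\psi:=\sqrt{v/\Gamma}$, so that $I=4\int|\nabla\psi|^2d\Gamma$, and let $g:=\sqrt v-\sqrt\Gamma=(\psi-1)\sqrt\Gamma$.

\step1 The vector field $Y:=x\jp x^{\alpha-2}$ satisfies $Y\cdot\nabla U-\dv Y\ge c\jp x^{2\alpha-2}-C\mathbf 1_{B_R}$ for some ball $B_R$. Let $\bar\psi\in[0,C]$ be the Lebesgue average of $\psi$ on $B_R$, and let $\varphi:=\psi-\bar\psi$. The moment bounds justify the integration by parts
\[
\int\varphi^2(Y\cdot\nabla U-\dv Y)\,d\Gamma=2\int\varphi\,Y\cdot\nabla\psi\,d\Gamma .
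\]
We use $|Y|\le\jp x^{\alpha-1}$, Young's inequality and the Poincar\'e inequality on $B_R$, where $\Gamma$ is bounded above and below. This gives $\int\varphi^2\jp x^{2\alpha-2}d\Gamma\le CI$. By the Cauchy--Schwarz inequality and the moment bounds,
\[
|1-\bar\psi|\le|1-\bar\psi^2|\le\int|\psi^2-\bar\psi^2|\,d\Gamma\le C\sqrt I .
\]
Hence
\begin{equation}\label{hardy}
\int g^2\jp x^{2\alpha-2}\,dx\le CI .
\end{equation}
Since $|v-\Gamma|=|g|(\sqrt v+\sqrt\Gamma)$, the first inequality follows, again by Cauchy--Schwarz.

\step2 Let $p:=\max(N+1,2N)$. As $g^2\le v+\Gamma$ has bounded moments, H\"older's inequality and \eqref{hardy} give $\int g^2\jp x^p\le CI^\gamma$. If $N=\alpha-1\ge1$, then $p=2\alpha-2$, and this holds with $\gamma=1$. From $\nabla g=\sqrt\Gamma\,\nabla\psi-\frac12g\nabla U$ we get $\|g\|_{H^1}^2\le CI^\gamma$.

We have $\psi^2\log\psi^2-\psi^2+1\le C(\psi-1)^2(1+\log_+\psi^2)$. Since $v\le C(1+g^2)$, we also have
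\[
\log_+\psi^2\le U_++\log_+v\le C\big(\jp x^p+|g|^{2/d}\big).
\]
The Sobolev embedding $H^1\subset L^{2+2/d}$ now yields
\[
H(v\,|\,\Gamma)\le C\int g^2\jp x^p+C\int|g|^{2+2/d}\le CI^\gamma.\qedhere
\]
\end{proof}

\begin{lem}\label{l:sub}
If $v_n\in\K$ and $I(v_n)\to0$, then a subsequence converges in $\M$ to a stationary measure $\mu\in\K$, and $\F(v_n)\to\F(\mu)$ along it.
\end{lem}

\begin{proof}
By Lemma~\ref{l:gibbs}, a subsequence of $\Gamma(v_n)$ has a limit $\mu$. By Lemma~\ref{l:lsi}, $v_n\to\mu$ along it, so $\mu=\Gamma(\mu)$. Also $H(v_n|\Gamma(v_n))\to0$, and \eqref{split} gives $\F(v_n)\to\G(\mu)=\F(\mu)$.
\end{proof}

\subsection{A \L ojasiewicz inequality for the free energy}

We use two classical results. The first is the inverse function theorem for analytic maps between Banach spaces \cite{BT}. The second is \L ojasiewicz's inequality \cite{Loj}: if $g$ is real-analytic near $0\in\R^n$, there is $\theta\in[1/2,1)$ such that $|g(z)-g(0)|^\theta\le C|\nabla g(z)|$ near $0$. The following lemma is a form of Simon's reduction.

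\begin{lem}\label{l:loj}
Let $\mathcal B$ be a Banach space, and let $\Gamma:\mathcal B\to\mathcal B$ and $\G:\mathcal B\to\R$ be analytic near a fixed point $\mu$ of $\Gamma$. Assume that $d\Gamma(\mu)$ is compact and that $\|d\G(v)\|\le C\|v-\Gamma(v)\|$ near $\mu$. Then there is $\theta\in[1/2,1)$ such that, near $\mu$,
\[
|\G(v)-\G(\mu)|\le C\|v-\Gamma(v)\|^{1/\theta}.
\]
If $1$ is not an eigenvalue of $d\Gamma(\mu)$, one may take $\theta=1/2$.
\end{lem}

\begin{proof}
Translate so that $\mu=0$, and put $S(v):=v-\Gamma(v)$. The operator $dS(0)$ is Fredholm of index zero. So there is a finite-rank operator $P$ such that $dS(0)+P$ is invertible. Let $\Psi$ be the analytic local inverse of $S+P$.

For $v$ near $0$, set $\bar v:=\Psi(Pv)$. Since $v=\Psi(Pv+S(v))$, we have $\|v-\bar v\|\le C\|S(v)\|$. As $S$ is locally Lipschitz, $\|d\G\|\le C\|S(v)\|$ on the segment $[v,\bar v]$. Therefore
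\[
|\G(v)-\G(\bar v)|\le C\|S(v)\|^2 .
\]
If $1$ is not an eigenvalue, we may take $P=0$. Then $\bar v=0$ and the proof is complete. Otherwise, let $g$ be the restriction of $\G\circ\Psi$ to the range of $P$. By \L ojasiewicz's inequality,
\[
|\G(\bar v)-\G(0)|^\theta\le C|\nabla g(Pv)|\le C\|d\G(\bar v)\|\le C\|S(v)\|.
\]
Since $1/\theta\le2$, the two estimates give the result.
\end{proof}

By Lemma~\ref{l:gibbs}, this applies in $\M$ at every stationary measure. Compactness turns it into a global inequality, which takes the place of any count of the stationary measures. A similar compactness argument gives finitely many critical values for the Keller--Segel energy in \cite{CS}.

\begin{prop}\label{p:global}
For every moment class $\K$, there are a finite nonempty set $\Lambda\subset\R$, an exponent $\gamma\in(1/2,1)$ and $c>0$ such that
\[
I(v)\ge c\,\min\big\{1,\dist(\F(v),\Lambda)\big\}^{1/\gamma}\qquad\text{for all }v\in\K .
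\]
\end{prop}

\begin{proof}
By Lemma~\ref{l:sub}, the stationary measures in $\K$ form a compact set. Cover it by finitely many open balls, centered at stationary measures $\mu_i$, on which Lemma~\ref{l:loj} holds with a common exponent $\theta\in(1/2,1)$. Let $\Lambda$ be a finite nonempty set containing all the $\G(\mu_i)$, and let $\gamma:=1/(2\theta)$.

By Lemma~\ref{l:sub} again, there is $\delta\in(0,1]$ such that every $v\in\K$ with $I(v)\le\delta$ lies in one of the balls. For such $v$, \eqref{split} and Lemma~\ref{l:lsi} give
\[
\dist(\F(v),\Lambda)\le H(v\,|\,\Gamma(v))+C\|v-\Gamma(v)\|_s^{1/\theta}\le C\,I(v)^\gamma .
\]
If $I(v)>\delta$, the claim holds with $c=\delta$.
\end{proof}

\subsection{Consequences for the forced equation}

A \emph{solution with forcing of size $m$} is a weakly continuous curve $(v_t)$ in a moment class which satisfies, in the sense of distributions,
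\begin{equation}\label{forced}
\partial_tv_t=\Delta v_t+\dv\big(v_t(\nabla V+\nabla Wv_t+f_t)\big),\qquad|f_t(x)|\le m\jp x^{a-1}.
\end{equation}
The main example is $v_t:=\mathcal L(X_t\,|\,A)$ for $t\ge t_0$, where $A\in\mathscr A_{t_0}$. By It\^o's formula, it satisfies \eqref{forced} with
\begin{equation}\label{cond}
f_t=\nabla W(u_t-v_t),\qquad m=C\sup_t\|u_t-v_t\|_\beta .
\end{equation}
We write $\xi_t:=\xi(v_t)$. The following lemma is standard for smooth data; it is proved in the Appendix.

\begin{lem}\label{l:diss}
Let $(v_t)$ be a solution in $\K$ with forcing of size $m\le m_0$, on a time interval starting at $t_0$.
\begin{itemize}
\item[\textup{(i)}] For $t\ge t_0+1$, $\Ent(v_t)$ is bounded by a constant depending only on $\K$ and $m_0$.
\item[\textup{(ii)}] The function $\F(v_t)$ is finite and locally absolutely continuous for $t>t_0$, and up to $t_0$ if $\Ent(v_{t_0})<\infty$. For almost every $t$,
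\begin{equation}\label{diss}
\frac d{dt}\F(v_t)=-\int\xi_t\cdot(\xi_t+f_t)\,dv_t\le-\frac12I(v_t)+Cm^2 .
\end{equation}
\item[\textup{(iii)}] If $\varphi\in C^1$ has a polynomially bounded gradient, then $\int\varphi\,dv_t$ is locally absolutely continuous for $t>t_0$, with derivative $-\int\nabla\varphi\cdot(\xi_t+f_t)\,dv_t$.
\end{itemize}
\end{lem}

The next estimate bounds the free energy from both sides in the middle of a long time window. It needs no rate of decay from earlier times.

\begin{prop}\label{p:window}
Fix a moment class $\K$, $\ell\in\R$ and $K>0$, and let $\gamma$ be given by Proposition~\ref{p:global}. There are $\delta,C>0$ with the following property. Let $T\ge1$, and let $(v_t)$ be a solution in $\K$ on $[T,8T]$, with forcing of size $m\le K/T$, such that $|\F(v_t)-\ell|\le\delta$ throughout. Then
\begin{gather}
\sup_{2T\le t\le4T}|\F(v_t)-\ell|\le CT^{-2\gamma},\label{w1}\\
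\int_{2T}^{4T}I(v_t)\,dt\le C(T^{-2\gamma}+m^2T),\qquad
\int_{2T}^{4T}\|\xi_t+f_t\|_{L^2(v_t)}\,dt\le C(T^{1/2-\gamma}+mT).\label{w2}
\end{gather}
\end{prop}

\begin{proof}
Let $E(t):=\F(v_t)-\ell$. Since $\Lambda$ is finite, we can choose $\delta\le1$ so that $\dist(\F(v_t),\Lambda)\ge|E(t)|$. By \eqref{diss} and Proposition~\ref{p:global},
\[
E'\le CT^{-2}-c|E|^{1/\gamma}.
\]
So there is a threshold $e=C'T^{-2\gamma}$ such that $E'\le-\frac c2|E|^{1/\gamma}$ wherever $|E|\ge e$.

Let $t\in[2T,4T]$, and suppose $E(t)>e$. As $E$ is decreasing wherever it exceeds $e$, we have $E>e$ on $[T,t]$. On this interval $(E^{1-1/\gamma})'\ge c'>0$, whence $E(t)\le(c'T)^{-\gamma/(1-\gamma)}$. If $E(t)<-e$, the same argument applies to $-E$ on $[t,8T]$, with time reversed. Since $\gamma/(1-\gamma)\ge2\gamma$, this proves \eqref{w1}.

Integrating \eqref{diss} gives the first bound in \eqref{w2}. The second follows by Cauchy--Schwarz.
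\end{proof}

\section{Global convergence}\label{s:global}

\subsection{Statement of the theorems}

\begin{thm}\label{t:main}
Assume \textup{(V-1)}, \textup{(V-2)}, \textup{(W-1)} and \textup{(W-2)}. For every solution satisfying \textup{(B)} and \textup{(M)}, there is a stationary measure $u_\infty$ such that $\|u_t-u_\infty\|_\beta\to0$ as $t\to\infty$.
\end{thm}

\begin{thm}\label{t:rate}
Assume moreover that $\alpha>2$ or that \textup{(FM)} holds. Let $\theta\in[1/2,1)$ be an exponent given by Lemma~\ref{l:loj} at $u_\infty$. If $\theta>1/2$, then for every $p$ and all large $t$,
\[
\|u_t-u_\infty\|_p^2+H(u_t\,|\,u_\infty)\le C_p\,t^{-2(1-\theta)/(2\theta-1)}.
\]
If $\theta=1/2$, the left-hand side decays faster than any power of $t$. It decays exponentially if, in addition, $N=\alpha-1\ge1$.
\end{thm}

For self-stabilizing processes, (B) can be proved.

\begin{cor}\label{c:self}
Let $W(x,y)=F(x-y)$ with $F$ even and $C^1$, and let $V$ satisfy \textup{(V-1)}. Assume one of the following.
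\begin{itemize}
\item[\textup{(a)}] $V$ satisfies \textup{(V-2)}, and $|\nabla F(x)|\le C\jp x^{a-1}$ for some $a\in(0,\alpha)$. Put $\beta:=|a-1|$.
\item[\textup{(b)}] $F$ is $C^2$, with $|\nabla^2F(x)|\le C\jp x^{q-2}$ and $x\cdot\nabla F(x)\ge c\jp x^q-C$ for some $q>1$. Either $V$ satisfies \textup{(V-2)} with an exponent $\alpha_0$, or $V=0$ and $\alpha_0:=0$. Put $\alpha:=\max(q,\alpha_0)$ and $\beta:=\max(1,q-1)$.
\end{itemize}
If $\alpha>2$ or \textup{(FM)} holds, then for every $\varepsilon>0$, every solution converges to a stationary measure. The convergence holds in relative entropy and in each norm $\|\cdot\|_p$, at least at a polynomial rate.
\end{cor}

The potentials of \cite{T1} satisfy (b) with $q=\deg F$ and $\alpha_0=\deg V\ge4$. The main theorem of \cite{T1} thus holds without its hypotheses on the stationary measures and on the initial density.

\subsection{Remarks on the assumptions}

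\subsubsection*{Property (B)}
It does not follow from the growth conditions. If $V(x)=|x|^2/2$ and $W(x,y)=-2x\cdot y$, then $\E X_t=e^t\,\E X_0$.

\subsubsection*{Property (M)}
Mass which is still far away exerts a force on the rest, and (M) makes this force integrable in time. Section~\ref{s:opt} shows that, for $\beta=0$, the function $h$ cannot be replaced by one of smaller order. We do not prove optimality for $\beta>0$.

\subsubsection*{The limit}
The theorems do not say which stationary measure is selected. The exponent $\theta$ is explicit only when $1$ is not an eigenvalue of $d\Gamma(u_\infty)$, in which case it equals $1/2$.

\subsection{Proof of Theorem \ref{t:main}}

\textit{Plan.} Around time $2^k$, we replace $u_t$ by the law of $X_t$ conditioned on an earlier visit to a fixed ball. This law has bounded moments and solves \eqref{forced} with a small forcing. We show that its free energy has a limit. We then apply Proposition~\ref{p:window} on each window and sum the displacements.

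\step1 By (B) and \eqref{growth}, the drift $b$ of \eqref{sde} satisfies $x\cdot b(t,x)\le C_0-c_0\jp x^\alpha$. So Lemma~\ref{l:mom} applies. Let $\tau$ be the hitting time defined there, and set
\[
T_k:=2^k,\qquad A_k:=\{\tau\le T_k-1\},\qquad m_k:=\sup_{t\ge T_k}\E\big[\jp{X_t}^\beta\mathbf 1_{A_k^c}\big].
\]
For $r\le T_k-1$, we have $A_k^c\subset\{\tau>r\}\in\mathscr A_r$. Lemma~\ref{l:mom}(i) then gives $m_k\le C\,\E[\jp{X_r}^\beta\mathbf 1_{\{\tau>r\}}]$. We integrate over $r\in[T_{k-1}-1,T_k-1]$ and sum over $k\ge1$. By Lemma~\ref{l:mom}(iii) and (M),
\begin{equation}\label{sum}
\sum_kT_km_k\le C\,\E\int_0^\tau\jp{X_r}^\beta\,dr<\infty .
\end{equation}
Note that $\mathbb P(A_k^c)\le m_k$. From now on, $k$ is large enough that $m_k\le1/2$.

\step2 Let $A$ be an event of positive probability of the form $\{\tau\in J\}$, with $J\subset[0,T_k-1]$. Apply Lemma~\ref{l:mom}(i) at time $\tau$. It shows that, for $t\ge T_k-1$, the laws $\mathcal L(X_t|A)$ lie in a moment class $\K$ independent of $A$ and $k$. By \eqref{cond} and Lemma~\ref{l:diss}(i), their entropies are uniformly bounded for $t\ge T_k$.

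Set $v^k_t:=\mathcal L(X_t|A_k)$. For $t\ge T_k$,
\begin{equation}\label{close}
\|u_t-v^k_t\|_\beta\le\mathbb P(A_k^c)\|v_t^k\|_\beta+m_k\le Cm_k .
\end{equation}
Thus $v^k$ is a solution with forcing of size $Cm_k$, and $m_k\le C/T_k$ by \eqref{sum}.

\step3 We prove that there is $\ell\in\R$ such that
\begin{equation}\label{level}
\sup_{T_k\le t\le8T_k}|\F(v_t^k)-\ell|\longrightarrow0 .
\end{equation}
By \eqref{diss}, for $T_k\le t\le t'\le8T_k$,
\[
\F(v^k_{t'})\le\F(v^k_t)+CT_km_k^2\le\F(v_t^k)+Cm_k .
\]
For $t\ge T_{k+1}$, we can write $v_t^{k+1}=(1-\lambda)v_t^k+\lambda w$ with $\lambda\le2m_k$. If $\lambda>0$, the law $w=\mathcal L(X_t|A_{k+1}\setminus A_k)$ is covered by Step 2. The entropy is convex, and the other terms of $\F$ change by $O(\lambda)$. Hence
\[
\F(v^{k+1}_t)\le\F(v_t^k)+Cm_k .
\]
The numbers $\ell_k:=\F(v^k_{T_k})$ are bounded below and satisfy $\ell_{k+1}\le\ell_k+Cm_k$. As $\sum m_k<\infty$, they have a limit $\ell$. For $T_k\le t\le8T_k=T_{k+3}$, the same two inequalities give
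\[
\ell_{k+3}-C(m_k+m_{k+1}+m_{k+2})\le\F(v_t^k)\le\ell_k+Cm_k .
\]
This proves \eqref{level}.

\step4 Proposition~\ref{p:window} now applies to $v^k$, with $T=T_k$, for all large $k$. Let $\varphi\in C^1$ with $|\varphi|\le1$ and $|\nabla\varphi|\le1$. By Lemma~\ref{l:diss}(iii), \eqref{w2} and \eqref{close}, for $t,t'\in[2T_k,4T_k]$,
\[
\Big|\int\varphi\,du_t-\int\varphi\,du_{t'}\Big|\le C\big(T_k^{1/2-\gamma}+T_km_k\big).
\]
The right-hand side is summable, by \eqref{sum} and because $\gamma>1/2$. The intervals $[2T_k,4T_k]$ are adjacent. So $(u_t)$ is Cauchy for the bounded Lipschitz distance, and converges weakly to a probability measure $u_\infty$.

\step5 By \eqref{close}, $v_t^k\to u_\infty$ weakly, uniformly for $t\in[2T_k,4T_k]$. By \eqref{w2}, there are times $t_k$ in these intervals with $I(v^k_{t_k})\to0$. Lemma~\ref{l:sub} shows that $u_\infty$ is stationary and that $\F(u_\infty)=\ell$.

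Weak convergence and the moment bounds give $Q(v^k_t-u_\infty)\to0$. With \eqref{split} and \eqref{level}, we get $H(v_t^k|u_\infty)\to0$, uniformly for $t\in[2T_k,4T_k]$. The theorem follows from \eqref{hell} and \eqref{close}. \qed

\subsection{Proofs of Theorem \ref{t:rate} and Corollary \ref{c:self}}

\begin{proof}[Proof of Theorem \ref{t:rate}]
By Lemma~\ref{l:mom}, $(u_t)_{t\ge1}$ lies in a moment class. It therefore converges to $u_\infty$ in every norm $\|\cdot\|_p$. Let $E(t):=\F(u_t)-\F(u_\infty)$. By Lemma~\ref{l:diss} with $f=0$, we have $E'=-I(u_t)$, and $E$ decreases to $0$ by Lemma~\ref{l:sub}.

Suppose that $\theta>1/2$, or that $\theta=1/2$ and $N=\alpha-1\ge1$. Put $\gamma:=1/(2\theta)$. By \eqref{split} and Lemmas \ref{l:lsi} and \ref{l:loj}, $E\le CI(u_t)^\gamma$ for large $t$. Hence $E(t)\le Ct^{-1/(2\theta-1)}$ in the first case, and $E(t)\le Ce^{-ct}$ in the second. Also $-E'\ge cE^\theta\sqrt{I(u_t)}$, so that
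\[
\int_t^\infty\sqrt{I(u_r)}\,dr\le CE(t)^{1-\theta}.
\]
Fix $t$, and apply Lemma~\ref{l:diss}(iii) to $\varphi:=W(u_t-u_\infty)$ on $[t,\infty)$. Using \eqref{growth} and \eqref{hell}, we obtain
\[
|Q(u_t-u_\infty)|\le C\|u_t-u_\infty\|_\beta\,E(t)^{1-\theta}\le C\sqrt{H(u_t|u_\infty)}\,E(t)^{1-\theta}.
\]
Now \eqref{split} gives $H(u_t|u_\infty)\le C(E+E^{2-2\theta})\le CE^{2-2\theta}$, and \eqref{hell} concludes. In the remaining case $\theta=1/2$, the inequality of Lemma~\ref{l:loj} also holds with every larger exponent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:self}]
\textit{Step 1.} In case (a), (W-2) follows from $\jp{x-y}^{a-1}\le C\jp x^{a-1}\jp y^{|a-1|}$.

In case (b), we use the potentials $V+F$ and $F(x-y)-F(x)-F(y)$, which give the same drift. The first satisfies (V-1) and (V-2). The second satisfies (W-2) with $a=q-1$, because
\[
|\nabla F(x-y)-\nabla F(x)|\le C\jp x^{q-2}\jp y^\beta .
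\]
Indeed, if $|y|\le\jp x/2$, this follows from the bound on $\nabla^2F$. Otherwise, the left-hand side is at most $C\jp y^{q-1}$, and $\jp x\le2\jp y$.

Property (M) holds, so it remains to prove (B). Lemma~\ref{l:mom}, applied on bounded time intervals, shows that all moments of $u_t$ are locally bounded on $(0,\infty)$.

\step2 Consider case (a). Let $p:=\max(2,\beta)$, and let $\phi$ be the function \eqref{phi}. The function $\jp x^{-2}\phi(r,x)$ is nondecreasing in $|x|$ and bounds $|\nabla^2\phi|$ up to a constant. So, for $|y|\le|x|$,
\[
|(\nabla\phi(r,x)-\nabla\phi(r,y))\cdot\nabla F(x-y)|\le C\jp x^{a-2}\phi(r,x).
\]
As $\nabla F$ is odd, the interaction term in It\^o's formula can be symmetrized. Together with the estimates in the proof of Lemma~\ref{l:mom}(i), this gives, for $1\le r\le t$,
\[
\frac d{dr}\E\,\phi(t-r,X_r)\le\E\Big[\frac{\phi(t-r,X_r)}{\jp{X_r}^2}\big(C\jp{X_r}^a-c\jp{X_r}^\alpha\big)\Big]\le\frac C{(1+t-r)^2}.
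\]
Thus $\|u_t\|_p\le C+\|u_1\|_p$.

\step3 Consider case (b). By Lemma~\ref{l:diss}, $\F(u_t)\le\F(u_1)<\infty$ for $t\ge1$. We have $F(x)\ge c|x|^q-C$. For all $\delta,r>0$ and $x_0\in\R^d$, we also have $\Ent(u)\ge-\delta\int|x-x_0|^r\,du-C_{\delta,r}$.

If $\alpha_0>0$, it follows that $\int|x|^{\alpha_0}du_t$ and $\iint|x-y|^q\,du_t\,du_t$ are bounded. The first bound puts mass $1/2$ in a fixed ball, and the second then bounds $\|u_t\|_q$.

If $V=0$, the mean $x_0$ of $u_t$ is constant, and $\int|x-x_0|^qdu_t\le\iint|x-y|^q\,du_t\,du_t$ by Jensen's inequality. So $\|u_t\|_q$ is again bounded. As $\beta\le q$, this proves (B).
\end{proof}

\section{Optimality of the moment condition}\label{s:opt}

We take $d=2$, $\varepsilon=2$, $0<\alpha\le2$ and
\begin{equation}\label{model}
V(x):=\jp x^\alpha,\qquad W(x,y):=-J\,\zeta(x)\cdot\zeta(y),\qquad\zeta(x):=\frac x{\jp x}.
\end{equation}
These potentials are analytic and satisfy our assumptions with $\beta=0$. The drift is globally Lipschitz in $x$, and depends on the law only through the bounded vector $z(u):=\int\zeta\,du$. So Picard iteration gives a unique solution for every initial law. By Theorem~\ref{t:main}, it converges as soon as $\int h\,du_0<\infty$.

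\begin{thm}\label{t:counter}
Let $J$ be large enough. For every continuous function $\omega\ge0$ such that $\omega/h\to0$ at infinity, there is a smooth initial density $u_0$, with finite entropy and $\int\omega\,du_0<\infty$, for which $u_t$ has no weak limit.
\end{thm}

If $\alpha<1$, we may take $\omega=V$. So even a solution with finite free energy may fail to converge.

\begin{proof}
\textit{Plan.} We place small packets of mass very far away, in alternating directions. For a time $T_k$, the $k$th packet exerts a torque of order $1/T_k$ on the bulk. If $u_t$ converged, this torque would dissipate more free energy than Proposition~\ref{p:window} allows.

\step1 Let $\pi$ be the probability measure proportional to $e^{-V}$. Then
\begin{equation}\label{Fz}
\F(v)=\F(\pi)+H(v\,|\,\pi)-\frac J2|z(v)|^2 .
\end{equation}
Fix a smooth density $\nu$, supported in the unit ball, with $z(\nu)\ne0$. Take $J$ so large that $\F(\nu)<\F(\pi)$.

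Let $e_k:=(1,0)$ for even $k$ and $e_k:=(0,1)$ for odd $k$. Given radii $R_k$, with $R_0=0$, let $\nu_k$ be the translate of $\nu$ by $R_ke_k$. For $k\ge1$, put
\[
T_k:=\frac{h(R_ke_k)}k,\qquad m_k:=\frac1{T_k},\qquad M:=\sum_{k\ge1}m_k,\qquad u_0:=(1-M)\nu+\sum_{k\ge1}m_k\nu_k .
\]
We choose the radii inductively, so large that
\[
R_k\ge R_{k-1}+3,\qquad T_k\ge4(R_{k-1}+2)^k,\qquad T_{k+1}\ge(k+1)T_k,\qquad m_k\int\omega\,d\nu_k\le2^{-k},
\]
and that $M$ is as small as Step 3 requires. Then $u_0$ is smooth, has finite entropy and integrates $\omega$. Moreover $\sum_{j>k}m_j=o(m_k)$. The supports of the $\nu_k$ are disjoint, and we let $r^k_t$ be the law of $X_t$ given that $X_0$ lies in the support of $\nu_k$. Since $|z|\le1$, the constants of Lemma~\ref{l:mom} do not depend on $u_0$.

\step2 We claim that
\begin{equation}\label{far}
\sup_{t\le8T_k}|z(r_t^k)-e_k|\longrightarrow0 .
\end{equation}
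If $\alpha<2$, then $T_k=o(R_k^{2-\alpha})$, and the drift is $O(R_k^{\alpha-1})$ on the ball of center $R_ke_k$ and radius $R_k/2$. Up to time $8T_k$ or the exit from this ball, the drift and the Brownian motion therefore move the particle by $o(R_k)$, in probability. This gives \eqref{far}.

If $\alpha=2$, the drift is $-2x+O(1)$, so $X_t-e^{-2t}X_0$ is bounded in $L^2$. For $t\le8T_k$, we have $e^{-2t}R_k\ge R_k\jp{R_ke_k}^{-16/k}\to\infty$. This gives \eqref{far} again.

\step3 We show that $z(u_t)$ stays away from $0$. By Lemma~\ref{l:mom}(i), the curve $(r^0_t)$ lies in a moment class independent of $u_0$. By \eqref{cond}, it is a solution with forcing of size $CM$. Let $\Lambda$ be the set given by Proposition~\ref{p:global} for this class, and choose $\ell_0\in(\F(\nu),\F(\pi))\setminus\Lambda$.

When $\F(r^0_t)$ is close to $\ell_0$, \eqref{diss} gives $\frac d{dt}\F(r^0_t)\le-c+CM^2$, which is negative for small $M$. Thus $\F(r^0_t)\le\ell_0$ for all $t$. By \eqref{Fz}, $|z(r^0_t)|^2\ge2(\F(\pi)-\ell_0)/J$. Since $|z(u_t)-z(r_t^0)|\le2M$, we get $\inf_t|z(u_t)|>0$ for small $M$.

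\step4 Suppose that $u_t$ converges weakly to $u_\infty$. Then $z_\infty:=z(u_\infty)\ne0$. Write $x^\perp:=(-x_2,x_1)$. We restrict $k$ to one parity, chosen so that $e:=e_k$ satisfies $z_\infty^\perp\cdot e\ne0$.

Let $v^k_t$ be the law of $X_t$ given $|X_0|\le R_{k-1}+1$. By Lemma~\ref{l:mom}(i) and the lower bound on $T_k$, the measures $v^k_t$ with $t\ge T_k/2-1$ lie in a single moment class. We have
\[
u_t-v^k_t=\sum_{j\ge k}m_j(r^j_t-v^k_t).
\]
So $v^k$ is a solution with forcing of size $C/T_k$, and $v^k_t\to u_\infty$ weakly, uniformly for $t\ge T_k/2$. By \eqref{far}, uniformly on $[T_k,8T_k]$,
\begin{equation}\label{push}
z(u_t)-z(v_t^k)=m_k\big(e-z_\infty+o(1)\big).
\end{equation}

By Lemma~\ref{l:diss}, $\F(v^k_t)$ is bounded on $[T_k/2,9T_k]$, and so is the integral of $I(v^k_t)$ over this interval. Each of the intervals $[T_k/2,T_k]$ and $[8T_k,9T_k]$ thus contains a time at which $I(v_t^k)\le C/T_k$. At these times, $\F(v^k_t)\to\ell:=\F(u_\infty)$ by Lemma~\ref{l:sub}. Since $\F(v_t^k)$ can increase by at most $C/T_k$ in between, it tends to $\ell$ uniformly on $[T_k,8T_k]$. Now \eqref{w1} gives
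\begin{equation}\label{flat}
\sup_{2T_k\le t\le4T_k}|\F(v_t^k)-\ell|\le CT_k^{-2\gamma}=o(m_k).
\end{equation}

\step5 Let $t\in[2T_k,4T_k]$. Write $v:=v^k_t$ and
\[
y:=\xi_t+f_t=\frac{\nabla v}v+\nabla V-J\,\nabla\big(\zeta\cdot z(u_t)\big).
\]
The field $x^\perp$ is divergence-free, $x^\perp\cdot\nabla V=0$ and $(x^\perp\cdot\nabla)\zeta=\zeta^\perp$. By \eqref{push},
\[
\int x^\perp\cdot y\,dv=-J\,z(v)^\perp\cdot z(u_t)=-Jm_k\big(z_\infty^\perp\cdot e+o(1)\big).
\]
As the second moment of $v$ is bounded, $\|y\|_{L^2(v)}\ge cm_k$ for large $k$.

Let $\varphi:=-J\zeta\cdot(e-z_\infty)$. By \eqref{push}, $f_t=m_k\nabla\varphi+o(m_k)$ uniformly. Lemma~\ref{l:diss} gives
\[
\frac d{dt}\Big(\F(v^k_t)+m_k\int\varphi\,dv_t^k\Big)=-\int(\xi_t+m_k\nabla\varphi)\cdot y\,dv
\le-\|y\|_{L^2(v)}^2+o(m_k)\|y\|_{L^2(v)}\le-\frac{c^2}2m_k^2 .
\]
The quantity in parentheses therefore decreases by at least $c^2m_k$ on $[2T_k,4T_k]$. But it varies by $o(m_k)$, by \eqref{flat} and the weak convergence of $v^k_t$. This is a contradiction.
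\end{proof}

\section{Singular interactions on the torus}\label{s:torus}

We return to the question of \cite{CJS}. The kernels considered there belong to $W^{1,1}(\mathbb T^d)$.

\begin{thm}\label{t:torus}
Let $V\in C^1(\mathbb T^d)$, and let $W(x,y)=F(x-y)$ with $F\in W^{1,1}(\mathbb T^d)$ even. Let $(u_t)$ be a weakly continuous curve of probability densities which solves \eqref{pde} in the sense of distributions, with $\sup_t\|u_t\|_{L^\infty}<\infty$. Then $u_t$ converges to a stationary measure in $L^p$ for every $p<\infty$.
\end{thm}

\begin{proof}
We take $\varepsilon=2$ and keep the definitions of $\Gamma$, $\G$, $Q$ and $I$. The role of $\M$ is played by $L^\infty$, and that of $\K$ by the probability densities bounded by $\sup_t\|u_t\|_{L^\infty}$. Convolution with $F$ maps bounded sets of $L^\infty$ to bounded sets of Lipschitz functions. Hence Lemma~\ref{l:gibbs} holds with the same proof, and Lemma~\ref{l:loj} applies in $L^\infty$.

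\step1 Let $v\in\K$ and $\rho:=\|v-\Gamma(v)\|_{L^2}$. The density $\Gamma(v)$ is bounded above and below, uniformly in $v$. So $H(v|\Gamma(v))\le C\rho^2$. The function $\psi:=\sqrt{v/\Gamma(v)}$ is bounded, and by the Poincar\'e inequality,
\[
\rho^2\le C\int(\psi-1)^2\,d\Gamma(v)\le2C\operatorname{Var}_{\Gamma(v)}(\psi)\le C'I(v).
\]

\step2 We pass from $L^2$ to $L^\infty$ by iterating $\Gamma$. We have $F\in L^{d/(d-1)}$ by Sobolev's inequality. By Young's inequality, on bounded subsets of $L^\infty$,
\[
\|\Gamma(w)-\Gamma(w')\|_{L^q}\le C\|F*(w-w')\|_{L^q}\le C\|w-w'\|_{L^p},\qquad\frac1q=\Big(\frac1p-\frac1d\Big)_+ .
\]
Let $w_j:=\Gamma^j(v)$. Then $\|w_j-w_{j+1}\|_{L^2}\le C\rho$ for $j\le d$, and $\|w_d-\Gamma(w_d)\|_{L^\infty}\le C\rho$. On each segment $[w_j,w_{j+1}]$ we have $\|w-\Gamma(w)\|_{L^2}\le C\rho$. Since $Q$ is bounded on $L^2$, \eqref{dG} gives $|\G(v)-\G(w_d)|\le C\rho^2$.

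\step3 The closure of $\Gamma^d(\K)$ is compact in $L^\infty$. Cover the fixed points of $\Gamma$ in it by finitely many balls from Lemma~\ref{l:loj}. If $\rho$ is small, $w_d$ lies in one of them. So there are a finite set $\Lambda$ and $\theta\in(1/2,1)$ such that, for small $I(v)$,
\[
\dist(\F(v),\Lambda)\le C\rho^2+C\rho^{1/\theta}\le CI(v)^{1/(2\theta)}.
\]
Thus Proposition~\ref{p:global} holds on the torus.

\step4 Parts (ii) and (iii) of Lemma~\ref{l:diss} hold with $f=0$, by the proof in the Appendix. Here the entropy is bounded by assumption, and the interaction term is handled by mollifying $F$, since $\nabla F*u_t$ is then approximated uniformly. So $\F(u_t)$ decreases to a limit $\ell$, and Proposition~\ref{p:window} holds with $m=0$. As in Step 4 of the proof of Theorem~\ref{t:main}, $u_t$ has a weak limit $u_\infty$.

It follows that $F*u_t\to F*u_\infty$ uniformly. Along times at which $I(u_t)\to0$, Step 1 shows that $u_\infty=\Gamma(u_\infty)$ and $\ell=\F(u_\infty)$. By \eqref{split}, $H(u_t|u_\infty)\to0$. This gives convergence in $L^1$, and hence in $L^p$.
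\end{proof}

\appendix
\section*{Appendix: Technical results}
\setcounter{section}{1}\setcounter{thm}{0}\setcounter{equation}{0}

\begin{lem}\label{l:mom}
Let $dX_t=\sqrt2\,dB_t+b(t,X_t)\,dt$, where $b$ has polynomial growth in $x$, uniformly in $t$, and $x\cdot b(t,x)\le C_0-c_0\jp x^\alpha$. The constants below depend only on $d,\alpha,\beta,c_0,C_0$ and $p>0$.
\begin{itemize}
\item[\textup{(i)}] For every stopping time $\sigma$, on $\{\sigma\le t\}$,
\[
\E\big[\jp{X_t}^p\,\big|\,\mathscr A_\sigma\big]\le C_p+\frac{\jp{X_\sigma}^{p+4}}{(t-\sigma+\jp{X_\sigma}^2)^2}\le C_p+\jp{X_\sigma}^p .
\]
\item[\textup{(ii)}] If $\alpha>2$, then $\E\jp{X_t}^p\le C_p(1+t^{-p/(\alpha-2)})$.
\item[\textup{(iii)}] There is $R$ such that $\tau:=\inf\{t:|X_t|\le R\}$ satisfies $\E\int_0^\tau\jp{X_t}^\beta\,dt\le C\,\E h(X_0)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $L:=\Delta+b\cdot\nabla$.

(i) For $r\ge0$, set
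\begin{equation}\label{phi}
\phi(r,x):=\frac{\jp x^{p+4}}{(r+\jp x^2)^2}.
\end{equation}
We have $\nabla\phi=\lambda\phi\jp x^{-2}x$ with $\lambda\in[p,p+4]$, and $|\partial_r\phi|+|\nabla^2\phi|\le C\jp x^{-2}\phi$. Therefore
\[
-\partial_r\phi+L\phi\le\jp x^{-2}\phi\,\big(C-pc_0\jp x^\alpha\big)\le\frac{C'}{(1+r)^2},
\]
because the middle expression is negative outside a fixed ball. So $\phi(t-r,X_r)+C'\int_r^t(1+t-r')^{-2}dr'$ is a nonnegative local supermartingale for $r\in[0,t]$. Optional stopping and Fatou's lemma give (i).

(ii) Conditionally on $|X_0|\le n$, all moments are bounded by (i). By It\^o's formula and Jensen's inequality, the conditional $p$th moment $y(t)$ satisfies $y'\le C-cy^{1+(\alpha-2)/p}$. This gives the bound, independently of $n$. Let $n\to\infty$.

(iii) We have $\nabla h=\jp x^{\beta-\alpha}x$. Hence $Lh\le\jp x^{\beta-\alpha}(C-c_0\jp x^\alpha)\le-\frac{c_0}2\jp x^\beta$ for $|x|\ge R$, if $R$ is large. As $h\ge0$, It\^o's formula and localization give (iii).
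\end{proof}

\begin{proof}[Proof of Lemma \ref{l:diss}]
Let $b:=-\nabla V-\nabla Wv_t-f_t$. Then $\int|b|^2dv_t\le K$, where $K$ depends only on $\K$ and $m_0$. Write $I_0(v):=\int|\nabla v|^2/v$.

\step1 Let $v^\delta$ and $j^\delta$ be the convolutions of $v_t$ and $bv_t$ with the Gaussian kernel of variance $\delta$. They satisfy $\partial_tv^\delta=\Delta v^\delta-\dv j^\delta$. These functions and their space derivatives decay faster than any power, and $|\log v^\delta|\le C_\delta\jp x^2$. So we may differentiate and integrate by parts:
\begin{equation}\label{moll}
\frac d{dt}\Ent(v_t^\delta)=-I_0(v_t^\delta)+\int\frac{j^\delta\cdot\nabla v^\delta}{v^\delta}\le-\frac12I_0(v^\delta_t)+\frac K2 .
\end{equation}
Here we used Jensen's inequality $\int|j^\delta|^2/v^\delta\le\int|b|^2dv_t$.

The Euclidean logarithmic Sobolev inequality \cite{Car} states that $I_0(v)\ge2\pi ed\,\exp(\frac2d\Ent(v))$. With \eqref{moll}, it bounds $\Ent(v^\delta_t)$ for $t>t_0$ by a nonincreasing function of $t-t_0$, which depends only on $K$ and $d$. As $\delta\to0$, $\Ent(v^\delta_t)\to\Ent(v_t)$, by convexity and lower semicontinuity. This proves (i), and the finiteness of the entropy for $t>t_0$.

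\step2 Let $\Ent(v_{t_1})<\infty$ and $t_2>t_1$. By \eqref{moll}, lower semicontinuity and Fatou's lemma, $\int_{t_1}^{t_2}I_0(v_t)\,dt<\infty$. Fix $t$ with $I_0(v_t)<\infty$. The functions $\nabla v^\delta/\sqrt{v^\delta}$ and $j^\delta/\sqrt{v^\delta}$ converge almost everywhere on $\{v_t>0\}$ to $\nabla v_t/\sqrt{v_t}$ and $b\sqrt{v_t}$. By Jensen's inequality, their $L^2$ norms do not exceed those of the limits. Hence they converge in $L^2$. Dominated convergence in the time integral of \eqref{moll} gives
\[
\Ent(v_{t_2})-\Ent(v_{t_1})=-\int_{t_1}^{t_2}\!\!\int\frac{\nabla v_t}{v_t}\cdot(\xi_t+f_t)\,dv_t\,dt .
\]

\step3 Equation \eqref{forced} now reads $\partial_tv_t=\dv(v_t(\xi_t+f_t))$, with $\int_{t_1}^{t_2}\!\int|\xi_t+f_t|^2\,dv_t\,dt<\infty$. Truncating and mollifying the test function gives (iii). The same argument applies to $v_t\otimes v_t$ with the test function $W$. By symmetry, it gives
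\[
\frac d{dt}\,\frac12Q(v_t)=-\int\nabla Wv_t\cdot(\xi_t+f_t)\,dv_t .
\]
Adding the three terms of $\F$ yields the identity in \eqref{diss}. The inequality follows from $\int|f_t|^2dv_t\le Cm^2$.
\end{proof}

\end{document}
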